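\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{maintheorem}{MAIN THEOREM}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\pr}{\mathrm{pr}}

\begin{document}

\title[The Ambrose problem along a single geodesic]{Twin geodesics, compact syntheses and the Ambrose problem along a single geodesic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Ambrose conjecture, now a theorem, recovers a Riemannian manifold from its curvature along all the geodesics that leave one point. We show that a closed manifold with Anosov geodesic flow, for instance one of negative curvature, can be recovered from one function along one geodesic. If two such manifolds carry smooth, nowhere locally constant functions that take the same values along a dense geodesic of each, then they have a common finite Riemannian cover. This holds in every dimension, with no assumption of genericity or analyticity. We also prove versions of the Ambrose conjecture in which curvature is compared along a single geodesic.
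\end{abstract}

\maketitle

\section{Introduction}

Fix points $p_1$, $p_2$ in two complete Riemannian manifolds $(M_1,g_1)$, $(M_2,g_2)$, and a linear isometry $L:T_{p_1}M_1\to T_{p_2}M_2$. To a geodesic $\gamma_1$ with $\gamma_1(0)=p_1$ we associate the geodesic $\gamma_2$ with initial velocity $L(\dot\gamma_1(0))$. Parallel transport along both curves extends $L$ to linear isometries
\[ I_t:T_{\gamma_1(t)}M_1\to T_{\gamma_2(t)}M_2 .\]

\begin{dfn}
The curvature tensors $R_1$, $R_2$ are \textbf{$L$-related along $\gamma_1$} if $I_t^*R_2=R_1$ for all $t\ge0$. They are \textbf{$L$-related to first order} along $\gamma_1$ if, in addition, $I_t^*(\nabla R_2)=\nabla R_1$ for all $t\ge0$.
\end{dfn}

When the curvature tensors are $L$-related along every geodesic from $p_1$, Cartan's lemma shows that $L$ is the differential of a local isometry (see \cite{CE}). In 1956, W.~Ambrose \cite{Ambrose} obtained a global isometry by comparing curvature along broken geodesics, and asked whether the smaller family of unbroken geodesics would do.

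The answer for surfaces came from the work of J.~Hebda \cite{Hebda87,Hebda94} and J.~Itoh \cite{Itoh}. Hebda \cite{Hebda10} settled the case of generic metrics in 2010. In 2015, P.~Angulo \cite{Angulo} gave a different proof for generic $3$-manifolds, by building a common covering of $M_1$ and $M_2$. The general case appeared in 2026, in a paper of A.~Lytchak and A.~Petrunin.

\begin{theorem}[\cite{LP}]\label{thm:LP}
If $M_1$ and $M_2$ are simply connected and their curvature tensors are $L$-related along every geodesic from $p_1$, then $L$ is the differential of an isometry $M_1\to M_2$.
\end{theorem}

Behind this line of work is the question of how little one has to measure along geodesics in order to know a manifold. Theorem \ref{thm:LP} still uses an $(n-1)$-parameter family of geodesics, and a tensor along each of them. We show that for a large class of closed manifolds, one geodesic and one scalar are enough.

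\begin{dfn}
An \textbf{Anosov manifold} is a closed Riemannian manifold whose geodesic flow is Anosov. A unit speed geodesic $\gamma$ is \textbf{dense} if $\dot\gamma([0,\infty))$ is dense in the unit tangent bundle.
\end{dfn}

Closed manifolds of negative sectional curvature are Anosov, and almost every geodesic of an Anosov manifold is dense \cite{Anosov}. Measurements along a geodesic do not change if we lift it to a covering. So the most that they can produce is the following object, whose name we take from \cite{Angulo} (see also \cite{ONeill}).

\begin{dfn}
A \textbf{compact synthesis} of $(M_1,\gamma_1)$ and $(M_2,\gamma_2)$ is a closed Riemannian manifold $N$, together with Riemannian coverings $q_i:N\to M_i$ and a dense geodesic $\gamma$ of $N$ such that $q_i\circ\gamma=\gamma_i$ for $i=1,2$.
\end{dfn}

\begin{maintheorem}\label{main:function}
Let $\gamma_1$, $\gamma_2$ be unit speed geodesics of Anosov manifolds $M_1$, $M_2$. Assume that $\gamma_1$ is dense, and that either $\gamma_2$ is dense or $\dim M_2\le\dim M_1$. Let $f_i:M_i\to\RR^k$ be smooth maps such that
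\[ f_1(\gamma_1(t))=f_2(\gamma_2(t))\qquad\text{for all } t\ge0 .\]
If $f_1$ is not constant on any nonempty open set, then $(M_1,\gamma_1)$ and $(M_2,\gamma_2)$ have a compact synthesis, and $f_1\circ q_1=f_2\circ q_2$.

If both metrics are real analytic, it is enough that $f_1$ be nonconstant.
\end{maintheorem}

The main case is $k=1$. The single real function $t\mapsto f_1(\gamma_1(t))$ then determines the dimension, the universal Riemannian cover and the commensurability class of $M_1$. The function $f_1$ is not known in advance, and it need not be related to the metric. If we take it to be the scalar curvature, or the list of all scalar invariants of the curvature tensor, we are led to the first case of the next result.

An open set is \emph{curvature homogeneous} if the curvature tensors at any two of its points correspond under some linear isometry.

\begin{maintheorem}\label{main:curvature}
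Let $M_1$ be an Anosov manifold that is not locally symmetric, let $M_2$ be a closed manifold of the same dimension, and suppose that their curvature tensors are $L$-related along one dense geodesic $\gamma_1$. Then $(M_1,\gamma_1)$ and $(M_2,\gamma_2)$ have a compact synthesis in each of the following cases:
\begin{enumerate}
\item $M_2$ is Anosov, and $\nabla R_1=0$ on every curvature homogeneous open subset of $M_1$;
\item the curvature tensors are $L$-related to first order along $\gamma_1$.
\end{enumerate}
\end{maintheorem}

The condition on $M_1$ in (1) holds for all surfaces, for all metrics whose scalar curvature is nowhere locally constant, and for all analytic metrics that are not curvature homogeneous. Case (2) puts no further condition on either metric.

Locally symmetric spaces are a true exception, since there are incommensurable hyperbolic manifolds. However, if $M_1$ is locally symmetric and $\gamma_2$ is dense, then $\nabla_vR_2=0$ for a dense set of unit vectors $v$. So $M_2$ is locally symmetric too, and the universal covers are isometric by Cartan's theorem.

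Main Theorem \ref{main:function} has two other consequences.

\begin{cor}\label{cor}
Let $M_1$, $M_2$ be Anosov manifolds and let $f_i\in C^\infty(M_i)$, with $f_1$ not constant on any nonempty open set.
\begin{enumerate}
\item Let $\gamma_i$ be a random geodesic of $M_i$, for the normalized Liouville measure. The processes $f_1\circ\gamma_1$ and $f_2\circ\gamma_2$ have the same law if and only if $M_1$ and $M_2$ have a common finite Riemannian cover on which $f_1$ and $f_2$ lift to the same function.
\item Any homeomorphism of the unit tangent bundles that conjugates the geodesic flows and carries $f_1$ to $f_2$ is the differential of an isometry.
\end{enumerate}
\end{cor}

Whether a conjugacy alone forces the manifolds to be isometric is the marked length spectrum problem of Burns and Katok \cite{BK}. It has been solved for surfaces \cite{Otal,Croke,GLP}. In negative curvature it has also been solved when one metric is locally symmetric \cite{BCG} and when the two metrics are close \cite{GL}. To our knowledge it is open in general, and we use none of these results.

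There are several earlier results on reconstruction from observations along orbits. The theorem of F.~Takens \cite{Takens} recovers a \emph{generic} flow from the time series of a \emph{generic} function, up to conjugacy; it does not recover a metric. L.~Battista and J.~Souto \cite{BS} ask how much of a hyperbolic surface is determined by the times at which a geodesic crosses a multicurve, and they find non-isometric surfaces with the same data. A.~Gogolev and F.~Rodriguez Hertz \cite{GRH1,GRH2} use \emph{matching functions} to prove that a given conjugacy is smooth, and obtain a weighted marked length spectrum rigidity theorem for surfaces. The foliation that we use in Proposition \ref{prop:observable} is modelled on theirs.

Main Theorem \ref{main:curvature} does not follow from Theorem \ref{thm:LP} by taking limits along $\gamma_1$. Limits give each geodesic of $M_1$ a partner in $M_2$, but there is no evident reason why the partners of the geodesics through a point should meet. In Main Theorem \ref{main:function}, the hypothesis does not even mention a geometric invariant of the metrics. Thus, in contrast with the original Ambrose problem, most of our work goes into finding a first local isometry.

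The paper is organized as follows. Section \ref{sec:notation} lists the known facts that we use. In section \ref{sec:twins} we show that the closure of the curve $(\dot\gamma_1,\dot\gamma_2)$ is, over an open dense set, a smooth correspondence that preserves the contact forms. In section \ref{sec:synthesis} we build a compact synthesis, provided that this correspondence preserves the metrics. Section \ref{sec:vertical} is the core of the paper: we introduce the \emph{vertical gradient flow}, and use it to prove that the metrics are preserved wherever $df_1\neq0$. The main theorems are proved in section \ref{sec:proofs}, and section \ref{sec:further} describes what remains open.

\section{Notation}\label{sec:notation}

Riemannian manifolds are connected, of class $C^\infty$ and of dimension at least $2$. Geodesics have unit speed.

We write $\pi:TM\to M$ for the projection, $SM$ for the unit tangent bundle, $\phi_t$ for the geodesic flow and $X$ for its generator. The Liouville form on $TM$ is $\lambda_v(w)=\langle v,d\pi(w)\rangle$. The form $d\lambda$ is symplectic, and the restriction $\alpha$ of $\lambda$ to $SM$ is an invariant contact form with $\alpha(X)=1$. A vector $w\in T_vSM$ corresponds to the Jacobi field $J(t)=d\pi(d\phi_t(w))$, and hence to the pair $(J(0),J'(0))$.

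For an Anosov manifold, we need the following standard facts (see \cite{Anosov,FH}, and \cite{Klingenberg} for the last one).

\begin{itemize}
\item[(A1)] There is a continuous invariant splitting $\ker\alpha=E^s\oplus E^u$. The flow contracts $E^s$ and expands $E^u$ exponentially, and $d\alpha$ vanishes on each of them.
\item[(A2)] $E^s$ and $E^u$ are tangent to continuous foliations with smooth complete leaves. Points in the same stable (resp.\ unstable) leaf are asymptotic as $t\to+\infty$ (resp.\ $t\to-\infty$). Any two nearby points are joined by a stable arc, an orbit arc and an unstable arc.
\item[(A3)] Periodic orbits are dense, and almost every geodesic is dense.
\item[(A4)] $d\pi$ maps $\RR X\oplus E^u$ isomorphically onto $TM$.
\end{itemize}

A \emph{weak unstable leaf} is the union of the images of an unstable leaf under the flow. By (A4) and the compactness of $SM$, the pullback of $g$ to such a leaf is a complete metric. So $\pi$ restricts to a covering map from the leaf onto $M$.

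Let $P$ be the continuous field of endomorphisms of $TSM$ that equals $+1$ on $E^u$, $-1$ on $E^s$ and $0$ on $X$. We extend it to $TM\setminus0=SM\times\RR_+$ as $P\oplus0$. By (A1),
\begin{equation}\label{eq:skew}
d\lambda(Pa,b)+d\lambda(a,Pb)=0 .
\end{equation}
On a product of two such bundles, $\phi_t$ and $P$ act on both factors at once, and $\pr_1$, $\pr_2$ are the projections.

We also use two classical theorems.

\begin{theorem}[{\cite[3.4.3]{Federer}}]\label{thm:sard}
Let $F$ be a $C^\infty$ map from a manifold to a Euclidean space, and let $r\geq1$. The image of the set where $dF$ has rank less than $r$ is null for the Hausdorff measure $\mathcal H^r$.
\end{theorem}

\begin{theorem}[{\cite[Th\'eor\`eme 2.1]{Bony}}]\label{thm:bony}
Let $\Lambda$ be a closed subset of a manifold and $V$ a smooth vector field. Suppose that $V\rho(z)=0$ whenever $\rho$ is a smooth function and $\rho|_\Lambda$ has a local minimum at $z\in\Lambda$. Then every integral curve of $V$ that meets $\Lambda$ is contained in $\Lambda$.
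\end{theorem}

\section{Twin geodesics}\label{sec:twins}

\subsection{Observables}

An \emph{observable} is a smooth map $F:SM\to\RR^k$. For a finite set $T\subset\RR$ we write $F^T=(F\circ\phi_t)_{t\in T}$. The next result takes the place of Takens' theorem. Its conclusion is weaker, but it applies to every observable.

\begin{prop}\label{prop:observable}
Let $F$ be a nonconstant observable on an Anosov manifold. There is a finite set $T\subset[0,\infty)$ such that $F^T$ is an immersion at some point.
\end{prop}

\begin{proof}
We may assume that $k=1$. Let $\FF$ be the linear span of the functions $F\circ\phi_t$, $t\in\RR$, and put
\[ K_v=\bigcap_{G\in\FF}\ker d_vG .\]
Let $r\ge1$ be the largest codimension of $K_v$. It is attained on an open invariant set $O$. On $O$, the distribution $K$ is tangent to a smooth invariant foliation, given locally by the level sets of $r$ functions in $\FF$. We have to show that the leaves are points. This gives a suitable $T\subset\RR$, which can then be translated into $[0,\infty)$.

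\emph{Step 1: $\alpha$ vanishes on the leaves.} We have $X\in K_v$ exactly when $F$ is constant on the orbit of $v$. Such vectors form a closed set that misses every dense orbit, so it is nowhere dense. Let $v\in O$ be a periodic point outside this set, with period $\tau$. The subspace $K_v$ is invariant under $d_v\phi_\tau$, and the restrictions of this map to $\RR X$ and to $\ker\alpha$ have no eigenvalue in common. Hence $K_v$ is the sum of its intersections with these two subspaces, and so $K_v\subset\ker\alpha$. By (A3) and continuity, this inclusion holds on all of $O$.

\emph{Step 2: there is a compact periodic leaf.} Choose $T$ so that $F^T$ has rank $r$ somewhere, and let $\Sigma$ be the compact set where its rank is smaller. The image of $F^T$ has positive $\mathcal H^r$ measure, while $F^T(\Sigma)$ is null by Theorem \ref{thm:sard}. So the set of $v$ with $F^T(v)\notin F^T(\Sigma)$ is open and nonempty. On this set $F^T$ has constant rank $r$ and $\ker dF^T=K$. The fibres of $F^T$ in it are compact submanifolds, and their components are leaves. Take a periodic point $v$ in this set, with period $\tau$, and let $Z$ be its leaf. Then $Z$ is compact and $\phi_\tau(Z)=Z$.

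\emph{Step 3: $Z$ is a point.} Every $G\in\FF$ is constant on leaves, so in a foliation chart it depends only on the transverse coordinates. Therefore, if $dG$ vanishes at one point of $Z$, it vanishes at all of them.

Choose $G_1,\dots,G_r\in\FF$ with independent differentials at $v$. By the previous paragraph, the differentials are independent along all of $Z$. By Step 1, in a neighborhood of $Z$ we can write
\[ \alpha=\sum_j a_j\,dG_j \]
with smooth coefficients $a_j$. Define
\[ a:Z\to T^*_vSM,\qquad a(w)=\sum_j a_j(w)\,d_vG_j .\]
Equivalently, $a(w)=d_vG$ for any $G\in\FF$ such that $d_wG=\alpha_w$. Since $\phi_\tau$ preserves both $\FF$ and $\alpha$, this description shows that
\[ a(w)=a(\phi_{l\tau}(w))\circ d_v\phi_{l\tau}\qquad\text{for all } l\in\mathbb Z .\]
The set $a(Z)$ is bounded. Letting $l\to\pm\infty$, we find that $a(w)$ vanishes on $E^s_v$ and on $E^u_v$. So $a$ takes values in the line $\RR\alpha_v$, and since $Z$ is compact, $da=0$ at some point $w\in Z$. Any $u\in T_wZ$ then satisfies $da_j(u)=dG_j(u)=0$ for all $j$. Hence $\alpha(u)=0$ and $d\alpha(u,\cdot)=0$. As $\alpha$ is a contact form, $u=0$.
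\end{proof}

\subsection{The joining set}

\begin{dfn}
Let $M_1$ be an Anosov manifold of dimension $n$, and $M_2$ a closed manifold of dimension at most $n$. Geodesics $\gamma_1$ of $M_1$ and $\gamma_2$ of $M_2$ are \textbf{twins} if $\gamma_1$ is dense and there are observables $F_1$, $F_2$, with $F_1$ nonconstant, such that $F_1(\dot\gamma_1(t))=F_2(\dot\gamma_2(t))$ for all $t\ge0$.

We write $z(t)=(\dot\gamma_1(t),\dot\gamma_2(t))$. The \textbf{joining set} $\Lambda\subset SM_1\times SM_2$ is the closure of $z([0,\infty))$.
\end{dfn}

\begin{prop}\label{prop:twins}
If $\gamma_1$ and $\gamma_2$ are twins, then $\dim M_2=n$, and $\Lambda$ is the $\omega$-limit set of $z$. Moreover, there is an open dense invariant set $\Omega\subset SM_1$ such that $\Lambda_0=\Lambda\cap\pr_1^{-1}(\Omega)$ has the following properties.
\begin{enumerate}
\item $\Lambda_0$ is a smooth invariant submanifold that contains $z(\RR)$. Periodic points are dense in it.
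\item $\pr_1:\Lambda_0\to\Omega$ is a smooth finite covering, and $\pr_2:\Lambda_0\to SM_2$ is a local diffeomorphism.
\item There are a finite set $T\subset[0,\infty)$ and a time $t_0\ge0$ such that $F_2^T$ is an immersion at $\dot\gamma_2(t_0)$.
\item $\pr_1^*\alpha=\pr_2^*\alpha$ on $\Lambda_0$.
\item If $M_2$ is also Anosov, the tangent spaces of $\Lambda_0$ are $P$-invariant.
\end{enumerate}
\end{prop}

\begin{proof}
Let $m=2n-1$, and choose $T$ for $F_1$ as in Proposition \ref{prop:observable}. We have $\pr_1(\Lambda)=SM_1$, and
\begin{equation}\label{eq:match}
F_1^T\circ\pr_1=F_2^T\circ\pr_2\qquad\text{on }\Lambda .
\end{equation}
Let $\Sigma\subset SM_2$ be the set where $F_2^T$ has rank less than $m$. By Theorem \ref{thm:sard}, there is a point $v$ at which $F_1^T$ is an immersion and such that $F_1^T(v)\notin F_2^T(\Sigma)$. The fibre of $F_2^T$ over $F_1^T(v)$ is nonempty by \eqref{eq:match}, and the rank is $m$ at each of its points. So $\dim M_2=n$, and this fibre is a finite set $\{w_1,\dots,w_b\}$.

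Choose disjoint neighborhoods $O_j$ of the $w_j$, and smooth maps $\rho_j$, defined near $F_1^T(v)$, with $\rho_j\circ F_2^T=\mathrm{id}$ on $O_j$. Put $h_j=\rho_j\circ F_1^T$. Let $O$ be a small neighborhood of $v$, on which $F_1^T$ is an immersion and $h_j(O)\subset O_j$. By compactness, we may assume that $\Lambda\cap\pr_1^{-1}(O)$ lies in the union of the graphs of the $h_j$.

The sets $\{u\in O:(u,h_j(u))\in\Lambda\}$ are closed in $O$, so their boundaries are nowhere dense. Replace $O$ by a ball that misses these boundaries. Now each graph is either contained in $\Lambda$ or disjoint from it. For those contained in $\Lambda$, equation \eqref{eq:match} reads $F_2^T\circ h_j=F_1^T$, so $h_j$ is a local diffeomorphism.

The set $\Lambda$ is the union of the curve $z([0,\infty))$ and its $\omega$-limit set $\Lambda_\infty$, which is closed and invariant. A curve has measure zero in each graph, so the graphs contained in $\Lambda$ are contained in $\Lambda_\infty$. As $\gamma_1$ is dense, one of them contains $z(t_0)$ for some $t_0\ge0$. This proves (3), and it shows that $z(\RR)\subset\Lambda_\infty=\Lambda$.

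Put $\Omega=\bigcup_t\phi_t(O)$. Moving the graphs by the flow gives (2) and the first half of (1). Points of $\Lambda_0$ that lie over periodic points are periodic, because the covering is finite. They are dense by (A3).

Let $\xi\in\Lambda_0$ have period $\tau$. Then $d\pr_i$ conjugates the return map $d\phi_\tau$ of $T_\xi\Lambda_0$ with the return map of $T_{\pr_i(\xi)}SM_i$. Taking $i=1$, we see that the covectors fixed by the return map form a line. Both $\pr_1^*\alpha$ and $\pr_2^*\alpha$ lie in this line, and both take the value $1$ on the generator of the flow, so they agree at $\xi$. If $M_2$ is Anosov, the conjugacy $d\pr_2\circ(d\pr_1)^{-1}$ sends $E^s$ to $E^s$, $E^u$ to $E^u$ and $X$ to $X$. So its graph $T_\xi\Lambda_0$ is $P$-invariant. Now (4) and (5) follow by continuity.
\end{proof}

\section{Synthesis}\label{sec:synthesis}

Let $\gamma_1$ and $\gamma_2$ be twins. The submersions
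\[ e_i=\pi\circ\pr_i:\Lambda_0\to M_i \]
play the role that the two exponential maps have in the Ambrose problem. In this section $M_2$ need not be Anosov.

\begin{prop}\label{prop:synthesis}
If $e_1^*g_1=e_2^*g_2$ on $\Lambda_0$, then $(M_1,\gamma_1)$ and $(M_2,\gamma_2)$ have a compact synthesis.
\end{prop}

\begin{proof}
\emph{Step 1: local isometries.} The differentials of $e_1$ and $e_2$ have the same kernel. So near any $\xi\in\Lambda_0$ we have $e_2=\psi_\xi\circ e_1$, where $\psi_\xi$ is an isometry defined near $e_1(\xi)$. Differentiating along the flow gives $\pr_2=d\psi_\xi\circ\pr_1$. Thus a neighborhood of $\xi$ in $\Lambda_0$ is an open subset of the graph of $d\psi_\xi$ on unit vectors.

\emph{Step 2: a common covering.} Let $\xi\in\Lambda_0$ be periodic, and let $W$ be the weak unstable leaf of $\pr_1(\xi)$. Every backward orbit in $W$ approaches the orbit of $\pr_1(\xi)$. Since $\Omega$ is open and invariant, $W\subset\Omega$.

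By (A4), the universal cover of $W$ is identified with the universal cover $q:\widetilde M_1\to M_1$. Lifting through the covering $\Lambda_0\to\Omega$, we get a smooth map $\sigma:\widetilde M_1\to\Lambda_0$ that passes through $\xi$ and satisfies $e_1\circ\sigma=q$. By hypothesis,
\[ \varphi=e_2\circ\sigma:\widetilde M_1\to M_2 \]
is a local isometry. It equals $\psi_\xi\circ q$ near a point of $\sigma^{-1}(\xi)$.

Let $\Gamma$ be the group of deck transformations $\delta$ of $q$ with $\varphi\circ\delta=\varphi$, and put $N=\widetilde M_1/\Gamma$. The maps $q$ and $\varphi$ induce local isometries $q_i:N\to M_i$. These are coverings, because $N$ is complete.

\emph{Step 3: compactness.} Consider the equivariant map
\[ \iota=(dq_1,dq_2):SN\to SM_1\times SM_2, \]
and let $\UU$ be the interior of $\iota^{-1}(\Lambda_0)$. This set is invariant, and it is nonempty by Steps 1 and 2. The map $\iota:\UU\to\Lambda_0$ is a local diffeomorphism.

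We claim that it is injective. Suppose that $\iota(u)=\iota(u')=\eta$, with $u,u'\in\UU$. By Step 1, $q_2=\psi_\eta\circ q_1$ near both $\pi(u)$ and $\pi(u')$. Lift these two points to $\widetilde M_1$, and let $\delta$ be the deck transformation that sends the first lift to the second. The local isometries $\varphi\circ\delta$ and $\varphi$ agree on an open set, hence everywhere. So $\delta\in\Gamma$, and $u=u'$.

Thus $\iota$ identifies $\UU$ with an open invariant subset of $\Lambda_0$, and periodic points are dense in $\UU$. The foliations of (A2) lift from $SM_1$ to $SN$. Being open and invariant, $\UU$ contains the stable and unstable leaves of its periodic points. Its closure is therefore a union of stable leaves, a union of unstable leaves, and a union of orbits. By (A2) the closure is open, so $\UU$ is dense in $SN$.

It follows that $\iota(SN)\subset\Lambda$, and hence that $\UU=(dq_1)^{-1}(\Omega)$. Since $\iota$ is injective on this set, $q_1$ has no more sheets than the finite covering $\Lambda_0\to\Omega$. So $N$ is compact.

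Finally, $\iota(\UU)$ is open in $\Lambda$ and invariant, so it contains $z(\RR)$. Let $\gamma$ be the geodesic with $\dot\gamma(t)\in\UU$ and $\iota(\dot\gamma(t))=z(t)$. It projects to $\gamma_1$ and $\gamma_2$. Its forward orbit is dense in $\UU$, and therefore in $SN$.
\end{proof}

\section{The vertical gradient flow}\label{sec:vertical}

Throughout this section, $\gamma_1$ and $\gamma_2$ are twins, $M_2$ is Anosov, and $f_i:M_i\to\RR$ are smooth functions with $f_1\circ\gamma_1=f_2\circ\gamma_2$ on $[0,\infty)$. By continuity,
\begin{equation}\label{eq:f}
f_1\circ e_1=f_2\circ e_2\qquad\text{on }\Lambda_0 .
\end{equation}

\begin{prop}\label{prop:rigid}
We have $e_1^*g_1=e_2^*g_2$ at every point $\xi\in\Lambda_0$ such that $df_1\ne0$ at $e_1(\xi)$.
\end{prop}

\begin{remark}
This does not follow from contact geometry alone. Consider the hyperbolic metric $dr^2+e^{2r}|dx|^2$ on $\RR\times\RR^{n-1}$, with $n\ge3$, and let $(\tau,\eta)$ be the momenta dual to $(r,x)$. The map
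\[ (r,x,\tau,\eta)\mapsto(r,\,x+\eta/|\eta|,\,\tau,\,\eta) \]
is defined on an open dense invariant set. It preserves the geodesic flow, the Liouville form and the function $r$, but it does not come from an isometry. It is singular exactly at the multiples of $\nabla r$, and we have to exclude singularities of this kind. We will push pieces of $\Lambda_0$ towards the gradient direction, and compare the stable and unstable bundles there.
\end{remark}

\subsection{Patches}

\begin{dfn}
A \textbf{patch} is a nonempty open set $U\subset\Lambda_0$ that $(e_1,e_2)$ maps submersively onto an embedded submanifold $Y\subset M_1\times M_2$. Its \textbf{defect} is $d=\dim Y-n$. The patch is \textbf{regular} if $\xi_1$ and $\nabla f_1$ are linearly independent for every $(\xi_1,\xi_2)\in U$.
\end{dfn}

By the rank theorem, the union of the patches is dense in $\Lambda_0$. Since $\pr_1$ is open on $\Lambda_0$ and $n\geq2$, the union of the regular patches is dense in $e_1^{-1}(\{df_1\neq0\})$.

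Both projections $Y\to M_i$ are submersions. So
\[ A=TY\cap(TM_1\times0),\qquad B=TY\cap(0\times TM_2) \]
are integrable distributions of rank $d$. At $y=(x_1,x_2)$, we also regard $A_y$ as a subspace of $T_{x_1}M_1$, and $B_y$ as a subspace of $T_{x_2}M_2$.

As is usual for contact transformations, we describe a patch through a conormal bundle. For $y=(x_1,x_2)\in Y$, let
\[ \CC_y=\{(\xi_1,\xi_2)\in T_{x_1}M_1\times T_{x_2}M_2:\ \langle\xi_1,u_1\rangle=\langle\xi_2,u_2\rangle\text{ for all }(u_1,u_2)\in T_yY\}. \]
These spaces form a vector bundle $\CC\subset TM_1\times TM_2$ of rank $n-d$ over $Y$. Its total space has dimension $2n$.

\begin{lem}\label{lem:patch}
Let $U$ be a patch.
\begin{enumerate}
\item For $\xi,\eta\in\CC_y$ we have $\langle\xi_1,\eta_1\rangle=\langle\xi_2,\eta_2\rangle$. This defines an inner product on $\CC$, whose unit sphere bundle $S\CC\subset SM_1\times SM_2$ contains $U$ as an open subset.
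\item $\nu=(\nabla f_1,\nabla f_2)$ is a section of $\CC$.
\item If $d=0$, then $e_1^*g_1=e_2^*g_2$ on $U$.
\end{enumerate}
\end{lem}

\begin{proof}
The identity $\pr_1^*\alpha=\pr_2^*\alpha$ says that $U\subset\CC$. The cone $\RR_+U$ has dimension $2n$, so it is open in $\CC$, and it meets every fibre. The quadratic forms $|\xi_1|^2$ and $|\xi_2|^2$ agree on this cone, hence on all of $\CC$. This gives (1).

Item (2) is the derivative of the identity $f_1(x_1)=f_2(x_2)$, which holds on $Y$ by \eqref{eq:f}.

If $d=0$, then $Y$ is locally the graph of a diffeomorphism $\psi$, and $e_2=\psi\circ e_1$. The fibre $\CC_y$ is the graph of the adjoint of $d\psi$. By (1), $\psi$ is an isometry.
\end{proof}

\subsection{Invariance of the joining set}

\begin{dfn}
Let $V_i$ be the vector field on $SM_i$, tangent to the fibres of $\pi$, given by $V_i(v)=\nabla f_i-\langle\nabla f_i,v\rangle v$. The \textbf{vertical gradient flow} $\kappa_t$ is the flow of $V=(V_1,V_2)$ on $SM_1\times SM_2$.
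\end{dfn}

By Lemma \ref{lem:patch}, at a point $\xi\in S\CC$ we have $V(\xi)=\nu-\langle\nu,\xi\rangle\xi$. So $\kappa_t$ preserves each fibre of $S\CC$. If $\xi$ and $\nu$ are independent, the orbit of $\xi$ is the open half great circle through $\xi$ from $-\nu/|\nu|$ to $\nu/|\nu|$.

In particular $V$ is tangent to every patch, and so, by continuity, to $\Lambda_0$. This alone does not make $\Lambda$ invariant, because an orbit could leave it through a point of $\Lambda\setminus\Lambda_0$.

\begin{lem}\label{lem:invariant}
The vertical gradient flow preserves $\Lambda$.
\end{lem}

\begin{proof}
Since $\alpha(V_i)=0$, we can write $V=V^s+V^u$, where $V^s=\frac12(V-PV)$ and $V^u=\frac12(V+PV)$ are the stable and unstable components. These are continuous vector fields on all of $SM_1\times SM_2$. They are tangent to $\Lambda_0$, by Proposition \ref{prop:twins}(5).

Let $\xi\in\Lambda_0$ be periodic. The stable leaf of $\pr_1(\xi)$ is contained in $\Omega$. It is complete, and $V_1^s$ is a bounded continuous vector field on it. By Peano's theorem, $V_1^s$ has an integral curve through $\pr_1(\xi)$ that stays in this leaf and is defined for all times. Lift this curve to $\Lambda_0$, starting at $\xi$. The lift is an integral curve of $V^s$, because $V^s$ is tangent to $\Lambda_0$ and projects to $V_1^s$.

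The periodic points of $\Lambda_0$ are dense in $\Lambda$. By the Arzel\`a--Ascoli theorem, \emph{every} point of $\Lambda$ therefore lies on an integral curve $\RR\to\Lambda$ of $V^s$. The same holds for $V^u$. So if $\rho$ is smooth and $\rho|_\Lambda$ has a local minimum at some point, then $V^s\rho=V^u\rho=0$ there, and hence $V\rho=0$. Theorem \ref{thm:bony} applies to the smooth vector field $V$.
\end{proof}

\begin{lem}\label{lem:pole}
Let $U$ be a regular patch, and let $\xi\in U$ lie over $y\in Y$. The tangent space of $\CC$ at $\nu(y)+s\xi$ is $P$-invariant for every $s\ge0$. For $s>0$, the projection $\pr_1:\CC\to TM_1$ is a local diffeomorphism at that point.
\end{lem}

\begin{proof}
The set $\kappa_t(U)$ is open in $S\CC$, and it lies in $\Lambda$ by Lemma \ref{lem:invariant}. Since $\kappa_t$ is a product of diffeomorphisms of $SM_1$ and $SM_2$, the map $\pr_1:\kappa_t(U)\to SM_1$ is a local diffeomorphism. The part of $\kappa_t(U)$ that lies over $\Omega$ is therefore dense in $\kappa_t(U)$, and it is an open subset of $\Lambda_0$. By Proposition \ref{prop:twins}(5) and continuity, the tangent spaces of $S\CC$ are $P$-invariant on all of $\kappa_t(U)$.

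For $s>0$, the vector $\nu(y)+s\xi$ is a positive multiple of some $\kappa_t(\xi)$. Both claims follow in this case, since $P$ commutes with dilations and kills the radial direction. The case $s=0$ follows by continuity, as $\nu(y)\neq0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rigid}}

By Lemma \ref{lem:patch}(3) and continuity, it is enough to show that every regular patch $U$ has defect $0$. Fix $\xi\in U$, lying over $y=(x_1,x_2)$.

An element $\eta\in\CC$ defines the covector $u\mapsto\langle\eta_1,u_1\rangle=\langle\eta_2,u_2\rangle$ on $Y$. This identifies $\CC$ with the annihilator of $A\oplus B$ in $T^*Y$, since the assignment is injective and both bundles have rank $n-d$. The section $\nu$ corresponds to an exact form $\theta_1$, the differential of $f_1$ pulled back to $Y$. Complete it to a frame $\theta_1,\dots,\theta_{n-d}$ of $\CC$ near $y$, with $\theta_2(y)=\xi$.

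In the corresponding fibre coordinates $c_j$, we have $\pr_1^*\lambda=\sum c_j\theta_j$ on $\CC$. These coordinates identify all the tangent spaces of $\CC$ over $y$ with
\[ E=T_yY\oplus\RR^{n-d} .\]
At the point $\nu(y)+s\xi$, the form $\pr_1^*d\lambda$ becomes
\[ \omega_s=\omega_0+s\beta,\qquad\text{where}\quad \omega_0=\sum_j dc_j\wedge\theta_j,\quad \beta=(d\theta_2)_y .\]
The kernel of $\omega_0$ is $A_y\oplus B_y$. By Lemma \ref{lem:pole}, $\omega_s$ is nondegenerate for $s>0$, and $P$ induces endomorphisms $Q_s$ of $E$ that depend continuously on $s\ge0$. By \eqref{eq:skew},
\begin{equation}\label{eq:skews}
\omega_s(Q_sa,b)+\omega_s(a,Q_sb)=0\qquad\text{for all }a,b\in E .
\end{equation}
We will show that $\beta$ vanishes on $A_y\oplus B_y$, and that this forces $d=0$.

\emph{Step 1: splitting $A$ and $B$.} Let $D_i$ be the differential of the map $\nabla f_i:M_i\to TM_i$. The differential of the section $\nu$ is $D=(D_1,D_2)$. At $s=0$, it gives the inclusion of $T_yY$ in $E$. Where $\nabla f_i\ne0$, define
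\[ H_i^\pm(x)=\{u\in T_xM_i:\ PD_iu=\pm D_iu\} .\]
These spaces depend only on the point $x\in M_i$. We claim that at every point $y'=(x_1',x_2')$ of $Y$,
\begin{equation}\label{eq:split}
A=A^+\oplus A^-,\qquad B=B^+\oplus B^-,
\end{equation}
where $A^\pm=A\cap H_1^\pm(x_1')$ and $B^\pm=B\cap H_2^\pm(x_2')$.

First, observe that
\begin{equation}\label{eq:DA}
DA=T_{\nu(y')}\CC\cap(TTM_1\times0).
\end{equation}
Indeed, a vector $(w,0)$ in the right hand side projects to some $a\in A$. The difference $(w,0)-Da$ is tangent to the fibre $\CC_{y'}$ and has zero second component, so it vanishes by Lemma \ref{lem:patch}(1). The other inclusion is clear.

By \eqref{eq:DA} and Lemma \ref{lem:pole}, $DA$ is $P$-invariant. The endomorphism $P$ is diagonalizable, with eigenvalues $0$ and $\pm1$. Its kernel at $\nabla f_1$ projects under $d\pi$ to the line $\RR\nabla f_1$. But $A$ is orthogonal to $\nabla f_1$, because $\nu\in\CC$. So the eigenvalue $0$ does not occur in $DA$. This proves \eqref{eq:split} for $A$, and the proof for $B$ is the same.

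\emph{Step 2: $\beta(A^+,B^+)=\beta(A^-,B^-)=0$.} Let $a\in A_y$ and $b\in B_y$. Both lie in the kernel of $\omega_0$, so \eqref{eq:skews} reduces to
\[ s\,\big(\beta(Q_sa,b)+\beta(a,Q_sb)\big)=0 .\]
Divide by $s$ and let $s\to0$. If $a$ and $b$ are eigenvectors of $Q_0$ with the same eigenvalue $\pm1$, we get $\beta(a,b)=0$.

\emph{Step 3: $\beta(A^+,B^-)=\beta(A^-,B^+)=0$.} The two cases are alike, so take nonzero vectors $a\in A_y^+$ and $b\in B_y^-$. For any extensions to smooth sections $\tilde a$ of $A$ and $\tilde b$ of $B$,
\[ \beta(a,b)=-\theta_2([\tilde a,\tilde b]_y) .\]

Choose a curve $y(t)=(x_1,x_2(t))$ in $Y$ with initial velocity $b$. Its first coordinate is constant. So by \eqref{eq:split}, the spaces $A_{y(t)}$ all lie in the fixed space $H_1^+(x_1)\oplus H_1^-(x_1)$, and they are preserved by the fixed projection onto $H_1^+(x_1)$. Applying this projection to an arbitrary smooth extension of $a$ along the curve, we see that $\tilde a$ can be chosen with $\tilde a(y(t))\in H_1^+(x_1)$ for small $t$. Its derivative $a'$ at $t=0$ then lies in $H_1^+(x_1)$.

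In the same way, we choose $\tilde b$ so that its derivative $b'$ along a curve $(x_1(t),x_2)$ in $Y$ with initial velocity $a$ lies in $H_2^-(x_2)$. In product coordinates,
\[ [\tilde a,\tilde b]_y=(-a',b') .\]
This vector is tangent to $Y$, so $(-D_1a',D_2b')$ is tangent to $\CC$ at $\nu(y)$. Applying $\frac12(1+P)$, we find that $(-D_1a',0)$ is tangent to $\CC$ as well. By \eqref{eq:DA}, $a'\in A_y$, and then $b'\in B_y$. So the bracket lies in $A_y\oplus B_y$, where $\theta_2$ vanishes.

\emph{Step 4: conclusion.} Since $A$ and $B$ are integrable and annihilated by $\theta_2$, the form $\beta$ vanishes on $A_y$ and on $B_y$. By Steps 2 and 3, it vanishes on $A_y\oplus B_y$.

Let $a\in A_y$. The covector $\omega_1(a,\cdot)=\beta(a,\cdot)$ annihilates $A_y\oplus B_y$ and $\RR^{n-d}$, so it equals $\sum\mu_j\theta_j$ for some $\mu\in\RR^{n-d}$. This last covector is $\omega_1(\mu,\cdot)$. As $\omega_1$ is nondegenerate, $a=\mu$. The two vectors lie in complementary subspaces of $E$, so $a=0$. Hence $d=0$. \qed

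\begin{remark}
A regular patch has $n-d\ge2$, because $\xi$ and $\nu$ are independent in $\CC$. So for surfaces, Proposition \ref{prop:rigid} follows from Lemma \ref{lem:patch} alone. That lemma does not use the Anosov property of $M_2$. Therefore, when $n=2$, both main theorems hold for an arbitrary closed surface $M_2$.
\end{remark}

\section{Proof of the main theorems}\label{sec:proofs}

For a pair of twins, write $\Delta=e_1^*g_1-e_2^*g_2$. By Proposition \ref{prop:synthesis}, our task is to show that $\Delta=0$. A vector $w\in T_{z(0)}\Lambda_0$ gives Jacobi fields $J_i(t)=de_i(d\phi_t(w))$ along $\gamma_i$, and a function
\[ u_w(t)=\Delta(d\phi_t(w),d\phi_t(w))=|J_1(t)|^2-|J_2(t)|^2 .\]
Every forward half-orbit of $z$ is dense in $\Lambda_0$. So it is enough to find a half-line $[t_0,\infty)$ on which all the $u_w$ vanish.

\subsection{Functions along a geodesic}

\begin{proof}[Proof of Main Theorem \ref{main:function}]
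Both $f_1$ and $f_2$ are nonconstant. If $\gamma_2$ is dense, then $\dim M_2>\dim M_1$ would contradict Proposition \ref{prop:twins}, applied with the indices exchanged. So in all cases $\dim M_2\le\dim M_1$, and the observables $f_i\circ\pi$ make $\gamma_1$ and $\gamma_2$ twins.

Let $M^*\subset M_1$ be the nonempty open set where $df_1\neq0$. Proposition \ref{prop:rigid}, applied to each component of the $f_i$, shows that $\Delta=0$ on $e_1^{-1}(M^*)$. Since $e_1$ is an open map,
\begin{equation}\label{eq:flat}
\Delta\text{ vanishes to infinite order on }e_1^{-1}\big(\overline{M^*}\big).
\end{equation}

If $f_1$ is not constant on any nonempty open set, then $M^*$ is dense, and $\Delta=0$. If instead the metrics are analytic, each $u_w$ is analytic. It vanishes on the nonempty open set of times at which $\gamma_1(t)\in M^*$, so it vanishes identically, and again $\Delta=0$.

Proposition \ref{prop:synthesis} now gives a compact synthesis. The maps $f_1\circ q_1$ and $f_2\circ q_2$ agree along its dense geodesic, hence everywhere.
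\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) Finite coverings preserve the normalized Liouville measure, which gives one implication. For the other, choose in each $SM_i$ a compact set of measure greater than $1/2$ that consists of initial vectors of dense geodesics. Their images in $C([0,\infty))$ are compact sets of probability greater than $1/2$ for the common law, so they intersect. Main Theorem \ref{main:function} applies to the resulting pair of geodesics.

(2) Let $h$ be the homeomorphism, so that $f_2\circ\pi\circ h=f_1\circ\pi$. Apply Main Theorem \ref{main:function} to a dense geodesic and its image under $h$. The identity $dq_2=h\circ dq_1$ holds along a dense orbit of $SN$, and so everywhere. Hence $q_2$ is constant on the fibres of $q_1$. We get $q_2=\psi\circ q_1$ for a local isometry $\psi$ with $d\psi=h$, and $\psi$ is bijective because $h$ is.
\end{proof}

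\subsection{Curvature along a geodesic}

\begin{proof}[Proof of Main Theorem \ref{main:curvature}, case (1)]
The $O(n)$-invariant polynomials on the space of algebraic curvature tensors form a finitely generated algebra, and they separate orbits. Evaluating a finite set of generators on $R_i$ gives smooth maps $f_i:M_i\to\RR^k$, which agree along $\gamma_1$ and $\gamma_2$.

An open subset of $M_1$ is curvature homogeneous exactly when $f_1$ is constant on it. Since $M_1$ is not locally symmetric, the hypothesis shows that $f_1$ is nonconstant. So the geodesics are twins, and \eqref{eq:flat} holds. The hypothesis also gives $\nabla R_1=0$ outside $\overline{M^*}$.

By \eqref{eq:flat}, $u_w$ vanishes to infinite order at every $t$ with $\gamma_1(t)\in\overline{M^*}$. Consider a maximal interval of $[0,\infty)$ on which $\gamma_1(t)\notin\overline{M^*}$. It is bounded, because $\gamma_1$ is dense. On this interval $R_1$ is parallel along $\gamma_1$, and therefore $R_2$ is parallel along $\gamma_2$. Both Jacobi equations have constant coefficients in parallel frames, so $u_w$ agrees on the interval with an entire function. That function vanishes to infinite order at the right endpoint, so it is zero. Thus $u_w=0$ on $[0,\infty)$.
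\end{proof}

\begin{proof}[Proof of Main Theorem \ref{main:curvature}, case (2)]
For a unit vector $v$, let $\mathcal S_v$ be the symmetric endomorphism $u\mapsto(\nabla_vR)(u,v)v$. On each manifold, consider the observable
\[ F_i(v)=\big(\operatorname{tr}\mathcal S_v,\ \operatorname{tr}\mathcal S_v^2,\ \dots,\ \operatorname{tr}\mathcal S_v^n\big). \]
Z.~I.~Szab\'o \cite{Szabo} proved that if the eigenvalues of $\mathcal S_v$ are constant on the unit sphere of a tangent space, then $\nabla R=0$ at that point. So $F_1$ is nonconstant. The two observables agree along the geodesics, which are therefore twins.

For $t\ge0$, define
\[ \hat I_t:T_{\dot\gamma_1(t)}SM_1\to T_{\dot\gamma_2(t)}SM_2,\qquad \hat I_t(J,J')=(I_tJ,I_tJ') .\]
The maps $I_t$ carry Jacobi fields to Jacobi fields, so
\begin{equation}\label{eq:commute}
\hat I_{t+s}\circ d\phi_s=d\phi_s\circ\hat I_t\qquad\text{for } s,t\ge0 .
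\end{equation}

The derivative of $F_i$ at $v$ in the direction $(J,J')$ is a universal, orthogonally invariant expression in $v$, $J'$, $\nabla R$ and $\nabla^2_{J,v}R$. By the Ricci identity,
\[ \nabla^2_{J,v}R=\nabla^2_{v,J}R+R(J,v)\cdot R .\]
Here $\nabla^2_{v,\cdot}R$ is the covariant derivative of $\nabla R$ along the geodesic with velocity $v$. So all these terms are determined by $R$ and $\nabla R$ along that geodesic, and $dF_2\circ\hat I_t=dF_1$ for all $t\ge0$.

Take $T$ and $t_0$ as in Proposition \ref{prop:twins}(3). By \eqref{eq:commute}, $dF_2^T\circ\hat I_{t_0}=dF_1^T$. On the other hand, \eqref{eq:match} gives $dF_2^T(w_2)=dF_1^T(w_1)$ for every $(w_1,w_2)\in T_{z(t_0)}\Lambda_0$. As $dF_2^T$ is injective at $\dot\gamma_2(t_0)$, we get $w_2=\hat I_{t_0}w_1$. By \eqref{eq:commute}, $J_2(t)=I_tJ_1(t)$ for all $t\ge t_0$. So all the $u_w$ vanish on $[t_0,\infty)$.
\end{proof}

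\section{Further questions}\label{sec:further}

We do not know whether Main Theorem \ref{main:function} holds for all smooth metrics and all nonconstant functions. If $f_1$ is constant on a ball, the function $f_1\circ\gamma_1$ depends on the metric of that ball only through the exit vectors and the lengths of the geodesics that cross it. So the general statement would include a lens rigidity theorem.

In Main Theorem \ref{main:curvature}, when both manifolds are Anosov, the covariant derivative of the curvature is needed only if $M_1$ has an open subset that is curvature homogeneous but not locally symmetric. We expect that it is never needed. On such a subset the scalar invariants of $R_1$ are constant, and the method of section \ref{sec:vertical} gives nothing.

Finally, Propositions \ref{prop:observable} and \ref{prop:twins}(1)--(4) use only that there is a dense geodesic and that hyperbolic periodic orbits are dense. Uniform hyperbolicity enters in sections \ref{sec:synthesis} and \ref{sec:vertical}. It would be interesting to know whether one geodesic still determines the manifold under these weaker assumptions, which allow conjugate points.

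\end{document}
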